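\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\Nklt}{\operatorname{Nklt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cO}{{\cal O}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\begin{document}

\begin{center}
\large \bf Canonical thresholds of arbitrary non-singular\\
Fano complete intersections
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vspace{0.5cm}

\begin{quote}\small
We show that on every non-singular Fano complete intersection of index 1 and dimension $M\geqslant 91$ the global canonical and log canonical thresholds are computed by hyperplane sections. Nothing is assumed about the codimension, the degrees of the equations or general position. Both thresholds equal one if no equation has degree above $M-8\ln M$; for the other multidegrees they equal one for a general variety.

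Bibliography: 22 titles.
\end{quote}\vspace{0.3cm}

\noindent Key words: Fano variety, canonical threshold, log canonical centre, subadjunction, K\"ahler-Einstein metric.

\noindent MSC: 14E05, 14J45, 14M10

\section*{Introduction}

{\bf 0.1. Statement of the main result.} Fix integers $2\leqslant d_1\leqslant\dots\leqslant d_k$, $k\geqslant 1$, and put
$$
M=d_1+\dots+d_k-k,\qquad d=d_1\cdots d_k.
$$
Throughout, $F$ is a non-singular complete intersection of type $\underline d=(d_1,\dots,d_k)$ and dimension $M\geqslant 3$ in the complex projective space $\PP=\PP^{M+k}$. Its Picard group is generated by the hyperplane class $H=-K_F$. The {\it global canonical threshold} $\ct(F)$ is the supremum of the numbers $\lambda$ such that $(F,\frac{\lambda}{n}D)$ is canonical for all $n\geqslant 1$ and $D\in|nH|$. Asking for log canonicity instead, one gets $\lct(F)$. Clearly, $\ct(F)\leqslant\lct(F)\leqslant 1$.

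Pukhlikov \cite{P17} conjectured that $\ct(F)=1$ for a Zariski general $F$, and proved this when $d_k\geqslant 8$ and $M\geqslant 2k+3$. In high dimension we remove both numerical assumptions and, what is the main point, we treat all non-singular varieties instead of the general ones.

{\bf Theorem 0.1.} {\it Assume that $M\geqslant 91$, or that $M\geqslant\max\{55,2k\}$. Let $F$ be an arbitrary non-singular complete intersection of type $\underline d$.

{\rm (i)} For every reduced divisor $D\sim nH$ with $n\geqslant 2$ the pair $(F,\frac1n D)$ is canonical.

{\rm (ii)} In the definitions of $\ct(F)$ and $\lct(F)$ it suffices to take $n=1$. In particular, $\ct(F)=1$ if and only if all hyperplane sections of $F$ have canonical singularities.

{\rm (iii)} If $d_k\leqslant M-8\ln M$, then $\ct(F)=\lct(F)=1$. For the remaining types $\underline d$ these equalities hold when $F$ is Zariski general.}

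Since $d_k\leqslant M-k+2$, the condition in (iii) holds whenever $k\geqslant 8\ln M+2$. For instance, $\ct(F)=1$ for every non-singular intersection of $M\geqslant 91$ quadrics in $\PP^{2M}$.

{\bf Corollary 0.1.} {\it Every variety $F$ as in Theorem 0.1 satisfies the inequality $\lct(F)\geqslant M/(M+1)$ and carries a K\"ahler-Einstein metric.}

Some upper bound for $d_k$ in (iii) is necessary. Let $\underline d=(M+1)$ or $(2,M)$. Take
$$
x_0^{d_k-1}x_1+g(x_1,\dots,x_{M+k})=0
$$
for the last equation, with a general form $g$ of degree $d_k$, and if $k=2$ add a general quadric through $o=(1:0:\dots:0)$. By Bertini's theorem $F$ is non-singular, while the section $\{x_1=0\}$ has multiplicity at least $M$ at $o$. So $\ct(F)<1$. Some lower bound for $M$ is necessary, too: (i) implies birational superrigidity, which fails for threefolds of type $(2,3)$, see \cite{Pbook}. We do not claim that our bounds are optimal, and we do not settle Pukhlikov's conjecture for the finitely many types excluded from Theorem 0.1.\vspace{0.3cm}

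{\bf 0.2. Two estimates.} Set $m=\lceil M/2\rceil$. The main result rests on the following two facts.

{\bf Theorem 0.2.} {\it Let $M\geqslant 5$. If $(F,\frac1nD)$ is not canonical for some reduced divisor $D\sim nH$, $n\geqslant 2$, then}
$$
d>\left(0.62\cdot\frac{m-2}{\sqrt m}\right)^m.
$$

{\bf Theorem 0.3.} {\it Hyperplane sections of $F$ have at most isolated singularities. For $M\geqslant 55$ all these singularities are canonical, provided that either $d_k\leqslant M-8\ln M$ or $F$ is Zariski general.}

Let us derive Theorem 0.1. The number $0.62(m-2)/\sqrt m$ increases with $m$; it exceeds 3 for $m=28$ and exceeds 4 for $m=46$. On the other hand, $d_i\leqslant 2^{d_i-1}$ gives $d\leqslant 2^M\leqslant 4^m$, and for $M\geqslant 2k$ we have
$$
d\leqslant(1+M/k)^k\leqslant 3^{M/2}\leqslant 3^m.
$$
So (i) follows from Theorem 0.2. Discrepancies depend linearly on the boundary, hence only prime divisors matter for the thresholds. The thresholds of a hyperplane section are at most 1, and by (i) those of the other prime divisors are at least 1. Furthermore, a normal divisor $D\subset F$ has canonical singularities if and only if the pair $(F,D)$ is canonical \cite[Theorem 7.9]{Kol}. This proves (ii), and (iii) now follows from Theorem 0.3.

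By \cite[Theorem 1.6]{Zh}, applied with the trivial line bundle, an anticanonical divisor on a Fano manifold of dimension $M$ that is log canonical outside a finite set has log canonical threshold at least $M/(M+1)$. Together with (ii), this gives the inequality of Corollary 0.1. By \cite{Fuj}, a Fano manifold of dimension $M\geqslant 2$ satisfying that inequality is K-stable and admits a K\"ahler-Einstein metric.\vspace{0.3cm}

{\bf 0.3. The canonical threshold and birational rigidity.} The sum of two general members of a mobile linear system $\Sigma\subset|nH|$ is reduced. So Theorem 0.1 (i) gives $\ord_E\Sigma\leqslant n\,a(E,F)$ for every exceptional divisor $E$ over $F$, where $a(E,F)$ is the discrepancy. By the Noether-Fano inequality \cite[Chapter 2]{Pbook}, this implies superrigidity. It was shown in \cite{P05} that a product of primitive Fano varieties that have this property and log canonical threshold 1 is superrigid as well. We obtain

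{\bf Corollary 0.2.} {\it Every variety as in Theorem 0.1 is birationally superrigid. So is every direct product of such varieties, if each factor satisfies $d_k\leqslant M-8\ln M$.}\vspace{0.3cm}

{\bf 0.4. The structure of the paper.} Theorem 0.2 occupies Sections 1--3. Without conditions of general position, hypertangent divisors are not available. Instead, we start with one divisor that has a high order along $E$ and produce from it $m$ such divisors, meeting properly.

Section 1 contains two facts about a subvariety $W$ of codimension $c$. The class $K+(c+1)H$ is effective on a resolution of $W$, and for $c<M/2$ a boundary needs degree at least $c$ to have $W$ as a component of its non-klt locus. In Section 2 the first fact is used to move divisors off a log canonical centre, keeping control of their order along $E$. In Section 3 the second fact lets us repeat this in all codimensions below $m$, and B\'ezout's theorem then bounds $d$ from below. Theorem 0.3 is proved in Section 4.\vspace{0.3cm}

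{\bf 0.5. Historical remarks.} The equality $\ct(F)=1$ for general $F$ with $d_k\geqslant 8$ was obtained for $M\geqslant 4k+1$ in \cite{P06}, for $M\geqslant 3k+4$ in \cite{EP} and for $M\geqslant 2k+3$ in \cite{P17}. For $M$ above roughly $10k^2$, the codimension of the set where it may fail is estimated in \cite{P23}. For arbitrary non-singular $F$, the bound $\lct(F)\geqslant M/(M+1)$ for $k=1$ is in \cite{CP}. Zhuang \cite{Zh} proved that $\lct(F)>1/2$ for $M\geqslant 6k$, and that $F$ is superrigid and K-stable for $M\geqslant 10k$. K-stability of a general $F$ of any type is proved in \cite{CDG}.

Several ideas used below come from earlier work. Doubling the boundary and appealing to the inequality of \cite{dFEM} are features of Zhuang's proof. Differential forms were used to restrict subvarieties of Fano hypersurfaces in \cite{BS}, and Proposition 1.1 is related to the recent bound of Yu \cite{Yu} for families of lines. Section 2 relies on Kawamata's subadjunction \cite{Kaw}, in the form given by Ambro \cite{Amb}. It is a variant of the extension theorems of Hacon--McKernan \cite{HM} and Takayama \cite{Tak}; for applications of such theorems to base loci see \cite{BBP}. The use of an extremal extension imitates the $L^{2/p}$ extension argument of Berndtsson and P\u aun \cite{BP}. The base loci of Section 3 are valuative analogues of those studied in \cite{AI}.

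\section{Subvarieties of the complete intersection}

We first resolve the exterior powers of the extended cotangent bundle of $F$ by sums of line bundles (Subsection 1.1). The resolution is then applied to adjoint linear systems on subvarieties (Subsection 1.2) and to non-klt loci (Subsection 1.3).

Pull-backs of $H$ are again denoted by $H$. For an effective $\QQ$-divisor $B$ on $F$ the number $n(B)$ is defined by $B\sim_\QQ n(B)H$, and $\Nklt(B)$ is the closed set where the pair $(F,B)$ is not Kawamata log terminal (klt). For multiplier ideals and the vanishing theorems of Kawamata--Viehweg and Nadel we refer to \cite[Chapter 9]{Laz}.\vspace{0.3cm}

{\bf 1.1. A resolution.} The Jacobi matrix of the equations of $F$ has rank $k$ at every point of $F$. It therefore defines an exact sequence of vector bundles
$$
0\to{\cal N}=\bigoplus_{j=1}^k\cO_F(-d_j)\to{\cal V}=\cO_F(-1)^{\oplus(M+k+1)}\to{\cal E}\to 0.
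$$
By the Euler and conormal sequences, $\Omega_F$ is a subbundle of ${\cal E}$. For $c\geqslant 1$ we get an exact sequence of vector bundles
\begin{equation}\label{res}
0\to{\cal K}_c\to\dots\to{\cal K}_0\to\Lambda^c{\cal E}\to 0,\qquad
{\cal K}_i=S^i{\cal N}\otimes\Lambda^{c-i}{\cal V}.
\end{equation}
It stays exact after dualizing and after any pull-back. Each ${\cal K}_i$ is a direct sum of line bundles $\cO_F(-j)$ with $j\geqslant c$.

Let $W\subset F$ be an irreducible subvariety of codimension $c\geqslant 1$ and dimension $w=M-c$, and let $\rho\colon\widetilde W\to W$ be a projective resolution of singularities. The restriction of forms $\rho^*\Omega^w_F\to\omega_{\widetilde W}$ is non-zero, and $(\Omega^w_F)^\vee\cong\Omega^c_F(1)$ is a subbundle of $(\Lambda^c{\cal E})(1)$. Hence
\begin{equation}\label{nonzero}
H^0\bigl(\widetilde W,\omega_{\widetilde W}(1)\otimes\rho^*\Lambda^c{\cal E}\bigr)\neq 0.
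\end{equation}
\vspace{0.1cm}

{\bf 1.2. Adjoint linear systems.} We keep these notations.

{\bf Proposition 1.1.} {\it The linear system $|K_{\widetilde W}+(c+1)H|$ is non-empty.}

{\bf Proof.} By (\ref{res}) and (\ref{nonzero}), there are $i\leqslant c$ and $j\geqslant c-1\geqslant 0$ with $H^i(\omega_{\widetilde W}(-j))\neq 0$. So it is enough to prove the next claim.

{\bf Lemma 1.1.} {\it Let $Y$ be a non-singular projective scheme of pure dimension with a morphism to $\PP$ that is generically finite on each component. If $H^i(\omega_Y(-j))\neq 0$ for some $j\geqslant 0$, then $H^0(\omega_Y(i+1))\neq 0$.}

{\bf Proof.} We use induction on $i$, the case $i=0$ being clear. Let $i\geqslant 1$ and take the least possible $j\geqslant 0$. Then $H^i(\omega_Y(1-j))=0$, by minimality if $j>0$ and by Kawamata--Viehweg vanishing if $j=0$. Let $Y_1$ be the preimage of a general hyperplane. The sequence
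$$
0\to\omega_Y(-j)\to\omega_Y(1-j)\to\omega_{Y_1}(-j)\to 0
$$
shows that $H^{i-1}(\omega_{Y_1}(-j))\neq 0$. By induction, $\omega_{Y_1}(i)$ has a non-zero section. It lifts to a section of $\omega_Y(i+1)$, since $H^1(\omega_Y(i))=0$. Q.E.D.\vspace{0.3cm}

{\bf 1.3. Non-klt loci of small codimension.} Below the middle dimension, boundaries on $F$ obey the same bound as boundaries on the projective space.

{\bf Proposition 1.2.} {\it Let $B$ be an effective $\QQ$-divisor and $W$ an irreducible component of $\Nklt(B)$ of codimension $c<m$. Then $n(B)\geqslant c$.}

{\bf Proof.} Note that $w=M-c>c$. Suppose that $n(B)<c$, and let $Z$ be the subscheme defined by the multiplier ideal of $B$. By the Nadel and Kodaira theorems, $H^q(\cO_Z\otimes\omega_F(j))=0$ for $q>0$ and $j\geqslant c$. Put ${\cal G}=\Lambda^c{\cal E}^\vee\otimes\omega_F$. The dual of (\ref{res}) gives a right resolution of ${\cal G}|_Z$ of length $c$ by sheaves with no higher cohomology. Therefore $H^w({\cal G}|_Z)=0$.

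Let ${\cal I}\subset\cO_Z$ be the sheaf of sections supported on $W$. Since $W$ is a component of $Z$, the map ${\cal I}\to\cO_W$ is onto at the generic point of $W$. Its kernel has support of dimension at most $w$, and its cokernel of dimension less than $w$. So the map $H^w({\cal I}\otimes{\cal G})\to H^w({\cal G}|_W)$ is surjective. It factors through $H^w({\cal G}|_Z)$, whence $H^w({\cal G}|_W)=0$.

By duality, $\operatorname{Hom}({\cal G}|_W,\omega_W)=0$, where $\omega_W$ is the dualizing sheaf. As $\rho_*\omega_{\widetilde W}\subset\omega_W$, this contradicts (\ref{nonzero}). Q.E.D.

\section{Extension from a log canonical centre}

In this section we construct divisors that do not contain a given log canonical centre. After stating the result (Subsection 2.1), we find a suitable section on the centre (Subsection 2.2) and extend it to $F$ (Subsection 2.3).\vspace{0.3cm}

{\bf 2.1. The statement.} Fix an exceptional prime divisor $E$ over $F$ and write
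$$
v=\ord_E,\qquad A=a(E,F)+1.
$$
We call $W$ an {\it exceptional centre} of $(F,B)$ if the pair is log canonical at the generic point of $W$, exactly one divisor over $F$ with log discrepancy zero has centre containing $W$, and that centre equals $W$.

{\bf Proposition 2.1.} {\it Let $B$ be an effective $\QQ$-divisor and $W$ an exceptional centre of $(F,B)$ of codimension $c<M$, different from the centre of $E$. Then for every rational $L>n(B)+c$ there is an effective $\QQ$-divisor $G\sim_\QQ LH$, the support of which does not contain $W$, such that}
$$
v(G)>v(B)-A.
$$

We recall what is needed from \cite[Theorems 0.2 and 3.1]{Amb}. Here boundaries may have negative coefficients, and klt means that all log discrepancies are positive. Let $g\colon S\to V$ be a surjective morphism with connected fibres from a non-singular projective variety to a normal projective one. Let $\Gamma_S$ be a $\QQ$-divisor on $S$ with simple normal crossings support. Assume that $(S,\Gamma_S)$ is klt over the generic point of $V$, that $g_*\cO_S(-\lfloor\Gamma_S\rfloor)$ has rank 1, and that $K_S+\Gamma_S\sim_\QQ g^*R$ for a $\QQ$-Cartier divisor $R$.

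The {\it discriminant} is the divisor on $V$ with coefficient $1-\lambda_Q$ at a prime divisor $Q$, where $\lambda_Q$ is the log canonical threshold of $g^*Q$ with respect to $(S,\Gamma_S)$ over the generic point of $Q$. It is defined on higher models of $V$ by crepant base change. Then there is a projective resolution $\rho\colon\widetilde V\to V$, with discriminant $\Delta$, such that:
\begin{itemize}
\item[(A1)] $\rho^*R\sim_\QQ K_{\widetilde V}+\Delta+N$, where $N$ is nef;
\item[(A2)] for a $\QQ$-Cartier divisor $T$ on $V$, the pair $(S,\Gamma_S+g^*T)$ is klt if and only if $(\widetilde V,\Delta+\rho^*T)$ is klt.
\end{itemize}
\vspace{0.1cm}

{\bf 2.2. A section on the centre.} Put $t=n(B)$. Let $S$ be the divisor with log discrepancy zero and centre $W$; by assumption $S\neq E$. Take a projective log resolution $\pi\colon X\to F$ on which both appear, and write
$$
K_X+S+\Gamma=\pi^*(K_F+B),\qquad\Gamma_S=\Gamma|_S.
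$$
The components of $\Gamma$ with negative coefficients are exceptional. Those with coefficients at least 1 have images not containing $W$, so $(S,\Gamma_S)$ is klt over the generic point of $W$.

The divisor $-\lfloor\Gamma\rfloor-S$ is numerically equivalent over $F$ to $K_X+\{\Gamma\}$. By relative Kawamata--Viehweg vanishing, the ideal sheaf $\pi_*\cO_X(-\lfloor\Gamma\rfloor)$ maps onto $\pi_*\cO_S(-\lfloor\Gamma_S\rfloor)$. Thus, as sheaves of rational functions,
\begin{equation}\label{incl}
\pi_*\cO_S(-\lfloor\Gamma_S\rfloor)\subset\cO_W.
\end{equation}
At the generic point of $W$ the left hand side contains $\pi_*\cO_S$. It follows that the morphism $g\colon S\to V$ to the normalization $V$ of $W$ has connected fibres and satisfies the assumptions listed above, with $R=(t-1)H$.

{\bf Lemma 2.1.} {\it The discriminant $\rho_*\Delta$ on $V$ is effective.}

{\bf Proof.} Suppose that $\lambda_Q>1$. Then every prime divisor of $S$ that maps onto $Q$ has coefficient less than 1 in $\Gamma_S+g^*Q$. Let $\xi$ be the generic point of the image of $Q$ in $W$. Choose a rational function on $V$ with a simple pole along $Q$ and zeros of high order along the other prime divisors over $\xi$. It lies in the stalk at $\xi$ of the left hand side of (\ref{incl}), but not in $\cO_{W,\xi}$, a contradiction. Q.E.D.

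{\bf Lemma 2.2.} {\it For some integer $p\geqslant 1$ with $pL\in{\mathbb Z}$ there is a non-zero section $\sigma$ of $\cO_W(pL)$ that extends to $F$ and is such that the pair $(S,\Gamma_S-\frac1p\dv_S\sigma)$ is klt.}

Here $\dv_S\sigma$ is the divisor of the pull-back of $\sigma$ to $S$.

{\bf Proof.} Fix a rational $L'$ with $t+c<L'<L$. By (A1), on $\widetilde V$ we have
$$
L'H-\Delta\sim_\QQ\bigl(K_{\widetilde V}+(c+1)H\bigr)+\bigl(N+(L'-t-c)H\bigr).
$$
The first summand is effective by Proposition 1.1, and the second is nef and big. So $L'H\sim_\QQ\Delta+\Theta$ with $\Theta\geqslant 0$. For sufficiently divisible $p$, the divisor $p(\Delta+\Theta)$ is the divisor on $\widetilde V$ of a rational section $\sigma_0$ of $\cO_V(pL')$. By Lemma 2.1, $\sigma_0$ is regular on $V$.

Let $h$ be a non-zero section of some $\cO_W(q)$, $q>0$, lying in the conductor ideal of $V\to W$. For $p$ large and divisible,
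$$
\sigma=\sigma_0\,h^{p(L-L')/q}
$$
is a section of $\cO_W(pL)$, and it extends to $F$ by Serre vanishing. On the non-singular variety $\widetilde V$ we have $\Delta-\frac1p\dv_{\widetilde V}\sigma\leqslant 0$, so this boundary is klt. Now apply (A2). Q.E.D.\vspace{0.3cm}

{\bf 2.3. Proof of Proposition 2.1.} The valuation $v$ takes finitely many values on the non-zero sections of $\cO_F(pL)$. Among the extensions of $\sigma$ to $F$ choose one, $U$, for which $v(U)$ is {\it maximal}. Set $G=\frac1p\dv U$; its support does not contain $W$. Put
$$
\Gamma'=\Gamma+(p-1)\pi^*G.
$$
Passing to a higher resolution, we may assume that the union of the supports of $S$, $\Gamma$ and $\pi^*G$ has simple normal crossings. This replaces $(S,\Gamma_S)$ by a crepant model, so Lemma 2.2 remains valid. Since
$$
pLH-\lfloor\Gamma'\rfloor-S\sim_\QQ K_X+\{\Gamma'\}+(L-t+1)H,
$$
the restriction map
\begin{equation}\label{restr}
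H^0(X,pLH-\lfloor\Gamma'\rfloor)\to H^0(S,pLH-\lfloor\Gamma'|_S\rfloor)
\end{equation}
is onto by Kawamata--Viehweg vanishing.

By Lemma 2.2, all coefficients of the divisor
$$
\Gamma'|_S-\dv_S\sigma=\Gamma_S-\tfrac1p\dv_S\sigma
$$
are less than 1. Hence $\dv_S\sigma\geqslant\lfloor\Gamma'|_S\rfloor$, that is, $\sigma$ belongs to the target of (\ref{restr}). Let $U'$ be a preimage. The negative part of $\Gamma'$ is exceptional, so $U'$ is a section of $\cO_F(pL)$, and it is another extension of $\sigma$.

The coefficient of $E$ in $\Gamma'$ is $v(B)+(p-1)v(G)-A+1$, and $v(U')$ is at least its integral part. By the choice of $U$,
$$
p\,v(G)=v(U)\geqslant v(U')>v(B)+(p-1)v(G)-A.
$$
Therefore $v(G)>v(B)-A$. Q.E.D.

\section{Base loci}

In this section we prove Theorem 0.2. We turn Proposition 2.1 into a bound for the base loci attached to $v$ (Subsection 3.1), iterate that bound (Subsection 3.2) and intersect the resulting divisors (Subsection 3.3).\vspace{0.3cm}

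{\bf 3.1. The base loci of a valuation.} For $x>0$ let $\Bs(x)\subset F$ be the set of common zeros of all sections $f$ of all $\cO_F(q)$, $q\geqslant 1$, with $v(f)>qx$. These sets increase with $x$. If $\Bs(x)\neq F$, then finitely many such sections define it. Raising them to a common degree $q$, we get a linear system $\Sigma(x)\subset|qH|$ with base locus $\Bs(x)$, all members of which satisfy $v>qx$.

{\bf Proposition 3.1.} {\it Let $1\leqslant c<M$, and let $B$ be an effective $\QQ$-divisor with $\codim\Nklt(B)>c$. If
$$
0<x<\frac{v(B)-A}{n(B)+c},
$$
then $\codim\Bs(x)>c$.}

{\bf Proof.} As $v(B)>x\,n(B)$, we have $\Bs(x)\neq F$. Suppose that $W$ is an irreducible component of $\Bs(x)$ of codimension at most $c$. The pair $(F,B)$ is klt at the generic point of $W$. Since $v(B)>A$, the centre of $E$ lies in $\Nklt(B)$ and so differs from $W$.

Let $T$ be the sum of $M+1$ general members of $\Sigma(x)$, and $s$ its log canonical threshold with respect to $(F,B)$ at the generic point of $W$. Then $0<s<1$, because $\mult_WT>M$. Put $B'=B+sT$. By Bertini's theorem, $\Nklt(B')\subset\Nklt(B)\cup\Bs(x)$. So $W$ is the only non-klt centre of $(F,B')$ containing $W$. Moreover,
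\begin{equation}\label{strict}
v(B')-A>x\,(n(B')+c).
\end{equation}

We now make $W$ exceptional by the usual tie-breaking. Let $\pi$ be a projective log resolution of $(F,B')$, and let $E_i$ be the components of $\pi^*B'$ and the exceptional divisors. Choose positive rational numbers $\gamma_i$ such that $\pi^*H-\sum\gamma_iE_i$ is ample and the non-zero ratios $\ord_{E_i}B'/\gamma_i$ are distinct. There is an effective $P\sim_\QQ H$ such that $\pi^*P-\sum\gamma_iE_i$ is a small multiple of a general very ample divisor. Let $\beta$ be the least of these ratios among the $E_i$ with centre $W$ and log discrepancy zero. For small rational $\varepsilon>0$, the subvariety $W$ is an exceptional centre for the boundary
$$
B''=(1-\varepsilon)B'+\varepsilon\beta P,
$$
and (\ref{strict}) still holds with $B''$ in place of $B'$.

Apply Proposition 2.1 to $B''$, with $L$ slightly greater than $n(B'')+c$. We get an effective $G\sim_\QQ LH$, not containing $W$, with $v(G)>xL$. This contradicts the inclusion $W\subset\Bs(x)$. Q.E.D.\vspace{0.3cm}

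{\bf 3.2. A sequence of boundaries.} Let $M\geqslant 5$, so that $m\geqslant 3$, and let $D$ be as in Theorem 0.2. Choose $E$ with
$$
v(D)>n(A-1).
$$
Set $b_c=4^{-c}\binom{2c}{c}$ and
$$
x_0=A-2,\qquad x_c=\tfrac23\,b_c\,(A-2)\quad\mbox{for}\quad c\geqslant 1.
$$

{\bf Proposition 3.2.} {\it We have $A\geqslant m$, and $\codim\Bs(x_c)>c$ for $c=0,\dots,m-1$.}

{\bf Proof.} Since $E$ is exceptional, $u=\frac2nv(D)-A>A-2\geqslant 0$. Take a rational $\theta<1$ close to 1. We construct effective $\QQ$-divisors $B_2,\dots,B_{m-1}$ such that
\begin{equation}\label{ind}
n(B_c)=\theta c,\qquad\codim\Nklt(B_c)\geqslant m,\qquad u_c=v(B_c)-A>0.
\end{equation}

Start with $B_2=\frac{2\theta}{n}D$. As $D$ is reduced and $n\geqslant 2$, the set $\Nklt(B_2)$ has no divisorial components. By Proposition 1.2 it has no components of codimension $2,\dots,m-1$ either. So (\ref{ind}) holds for $c=2$. The centre of $E$ lies in $\Nklt(B_2)$, and $A$ is at least the codimension of that centre. Hence $A\geqslant m$.

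Given $B_c$, Proposition 3.1 shows that
\begin{equation}\label{step}
\codim\Bs\left(\frac{u_c}{2c}\right)>c.
\end{equation}
Take a general member $T\sim qH$ of $\Sigma(u_c/2c)$ and set $B_{c+1}=B_c+\frac{\theta}{q}T$. By Bertini's theorem and (\ref{step}), every component of $\Nklt(B_{c+1})$ has codimension at least $c+1$. But $n(B_{c+1})=\theta(c+1)<c+1$, so by Proposition 1.2 every component has codimension at least $m$. Finally,
$$
u_{c+1}>\left(1+\frac{\theta}{2c}\right)u_c.
$$
This completes the construction, and for $2\leqslant c\leqslant m-1$ gives
$$
\frac{u_c}{2c}\geqslant\frac{u_2}{2c}\prod_{i=2}^{c-1}\left(1+\frac{\theta}{2i}\right).
$$
As $\theta\to 1$, the right hand side tends to $\frac23b_cu>x_c$. So for $c\geqslant 2$ the claim follows from (\ref{step}). For $c=1$ apply Proposition 3.1 to $B_2$, noting that $x_1=(A-2)/3<u_2/(2\theta+1)$ for $\theta$ close to 1. For $c=0$ we have $\Bs(x_0)\subset D$. Q.E.D.\vspace{0.3cm}

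{\bf 3.3. Proof of Theorem 0.2.} By Proposition 3.2, general members $\{f_c=0\}$ of the systems $\Sigma(x_c)$, $c=0,\dots,m-1$, meet in a set of pure codimension $m$. Replacing the $f_c$ by powers, we may assume that all $v(f_c)$ equal the same integer $l$. Then $\deg f_c<l/x_c$.

Let $o$ be a point on the centre of $E$. The ideal ${\mathfrak a}=(f_0,\dots,f_{m-1})$ has log canonical threshold at most $A/l$ at $o$. Let $Y$ be the section of $F$ by a general linear subspace of codimension $M-m$ through $o$. It is non-singular of dimension $m$, and the $f_c$ have finitely many common zeros on it. The threshold does not increase under restriction to $Y$ \cite[Section 9.5]{Laz}.

By \cite[Theorem 0.1]{dFEM}, an ideal of finite colength and threshold $\lambda$ at a non-singular point of an $m$-dimensional variety has Samuel multiplicity at least $(m/\lambda)^m$. Combining this with B\'ezout's theorem, we get
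$$
\left(\frac{ml}{A}\right)^m\leqslant\mult_o({\mathfrak a}|_Y)\leqslant d\prod_{c=0}^{m-1}\deg f_c<\frac{d\,l^m}{x_0\cdots x_{m-1}}.
$$
Since $A\geqslant m$, we have $m(A-2)/A\geqslant m-2$, and so
$$
d>\frac32\left(\frac{2(m-2)}{3}\right)^m\,\prod_{c=0}^{m-1}b_c.
$$
Wallis' inequality and Stirling's formula give, respectively,
$$
b_c>\frac{1}{\sqrt{\pi(c+\frac12)}},\qquad
\prod_{c=0}^{m-1}\left(c+\frac12\right)=\frac{(2m)!}{4^m\,m!}<\sqrt2\left(\frac me\right)^m.
$$
Therefore
$$
d>\frac{3}{2\sqrt[4]{2}}\left(\frac23\sqrt{\frac e\pi}\cdot\frac{m-2}{\sqrt m}\right)^m.
$$
The first factor exceeds 1, and $\frac23\sqrt{e/\pi}=0.6201\ldots$ Q.E.D. for Theorem 0.2.

\section{Hyperplane sections}

It remains to prove Theorem 0.3. We show that a non-canonical hyperplane section forces the class of $F$ to be large (Subsection 4.1), then bound the class from above (Subsection 4.2), and finally consider a general $F$ (Subsection 4.3).\vspace{0.3cm}

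{\bf 4.1. The conormal variety.} Put $\delta_i=d_i-1$. Let ${\cal C}\subset F\times\PP^\vee$ be the variety of pairs formed by a point and a hyperplane containing the tangent space to $F$ at that point. It has dimension $M+k-1$. It is the projective bundle associated with the ample vector bundle $\bigoplus\cO_F(\delta_i)$, and the projection $\gamma\colon{\cal C}\to\PP^\vee$ pulls $\cO(1)$ back to the tautological line bundle. Hence $\gamma$ is finite, which means that hyperplane sections have at most isolated singularities. In particular, they are normal. The top self-intersection of the tautological bundle is
$$
d^*=d\cdot h_M(\delta_1,\dots,\delta_k),
$$
where $h_M$ is the sum of all monomials of degree $M$.

{\bf Proposition 4.1.} {\it If a hyperplane section $D$ has a non-canonical singular point $o$, then $d^*\geqslant(M-1)^{M-1}$.}

{\bf Proof.} Let $J\subset\cO_{D,o}$ be the Jacobian ideal. As $D$ is Gorenstein, some divisor over $o$ has discrepancy at most $-1$. On a hypersurface the Mather discrepancy is the sum of the usual discrepancy and the order of $J$. So the Mather log canonical threshold of $J$ is at most 1. By \cite[Theorem 1.4]{dFM}, the multiplicity bound quoted in Subsection 3.3 holds on any Cohen--Macaulay variety, if one uses the Mather threshold. Thus
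$$
\mult_oJ\geqslant(M-1)^{M-1}.
$$

Consider the pencil spanned by $D$ and a general hyperplane section through $o$. The latter is non-singular, so the preimage of this pencil under $\gamma$ is a finite scheme, of length $d^*$. Choose local analytic coordinates $z_1,\dots,z_M$ on $F$ at $o$ such that the pencil is $\{f-sz_1=0\}$ and $D=\{f=0\}$. Near $(o,D)$, after eliminating $s=\partial_1f$, the preimage is given by the equations
$$
\partial_2f=\dots=\partial_Mf=0,\qquad f-z_1\partial_1f=0.
$$
So the first $M-1$ equations define a curve $P$, and $f-z_1\partial_1f$ does not vanish identically on any of its branches. On each branch $df=\partial_1f\,dz_1$. Hence $f$ and $z_1\partial_1f$ have the same order there, and $\ord f\leqslant\ord(f-z_1\partial_1f)<\infty$. We conclude that
$$
\mult_oJ\leqslant\operatorname{length}\cO_{D,o}/(\partial_2f,\dots,\partial_Mf)=(P\cdot D)_o\leqslant d^*.
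$$
Q.E.D.\vspace{0.3cm}

{\bf 4.2. An estimate for the class.} The first case of Theorem 0.3 follows from Proposition 4.1 and the next claim.

{\bf Proposition 4.2.} {\it If $M\geqslant 55$ and $d_k\leqslant M-8\ln M$, then $d^*<(M-1)^{M-1}$.}

{\bf Proof.} Put $y=\max\{d_k,M/4\}$. Replacing $\delta_k$ by $y$ and summing geometric series, we get
$$
d^*\leqslant My^M\prod_{i<k}\frac{\delta_i+1}{1-\delta_i/y}.
$$
For an integer $\delta$ with $1\leqslant\delta\leqslant y-1$,
$$
\frac{\delta+1}{1-\delta/y}=\prod_{j=1}^{\delta}\left(1+\frac{y+1}{j(y-j)}\right)\leqslant\left(\frac{2y}{y-1}\right)^{\delta}.
$$
Therefore
$$
d^*\leqslant My^M\left(\frac{2y}{y-1}\right)^{M-d_k+1},\qquad\mbox{where}\quad\frac{2y}{y-1}<2.2.
$$
If $y=M/4$, this gives $d^*\leqslant 0.55^MM^{M+1}$. Otherwise $y=d_k=M-r$ with $r\geqslant 8\ln M>10$. Since $y-1\geqslant M/5$, we have
$$
y^M\leqslant M^M\exp\left(-r-\frac{r^2}{2M}\right),\qquad
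\left(\frac{y}{y-1}\right)^r\leqslant\exp\frac{5r}{M}\leqslant\exp\frac{r^2}{2M}.
$$
As $8(1-\ln 2)>2.45$, it follows that
$$
d^*\leqslant 2.2\,M^{M+1}(2/e)^r\leqslant 2.2\,M^{M-1.45}.
$$
For $M\geqslant 55$ we have $0.55^MM^2<1/e$ and $M^{0.45}>6>2.2\,e$. So in both cases $d^*<M^{M-1}/e<(M-1)^{M-1}$. Q.E.D.\vspace{0.3cm}

{\bf 4.3. End of the proof of Theorem 0.3.} Fix a point $o$, and in affine coordinates centred at $o$ fix the linear parts $q_{i,1}$ of the equations of $F$. The restrictions of their quadratic parts $q_{i,2}$ to $T_oF$ form an arbitrary $k$-tuple of quadratic forms in $M$ variables. A hyperplane section singular at $o$ is cut out by $\sum\lambda_iq_{i,1}$ for some $\lambda\in\PP^{k-1}$, and the quadratic part of its local equation on $F$ is $-\sum\lambda_iq_{i,2}|_{T_oF}$.

For given $(o,\lambda)$, this form has rank at most 2 on a set of tuples of codimension $\binom{M-1}{2}$. That is more than $M+k-1$, because $k\leqslant M$ and $M\geqslant 55$. So on a general $F$ every singular point of every hyperplane section is quadratic of rank at least 3. A general surface section through such a point has an ordinary double point, so the singularity is canonical by inversion of adjunction \cite[Theorem 7.9]{Kol}.

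Q.E.D. for Theorem 0.3.

\begin{thebibliography}{99}\small

\bibitem{Amb} Ambro F., Shokurov's boundary property. J. Differential Geom. {\bf 67} (2004), 229--255; arXiv:math/0210271.

\bibitem{AI} Ambro F. and Ito A., Successive minima of line bundles. Adv. Math. {\bf 365} (2020), 107045.

\bibitem{BS} Beheshti R. and Starr J., Rational surfaces in index-one Fano hypersurfaces. J. Algebraic Geom. {\bf 17} (2008), 255--274.

\bibitem{BP} Berndtsson B. and P\u aun M., Bergman kernels and subadjunction. arXiv:1002.4145.

\bibitem{BBP} Boucksom S., Broustet A. and Pacienza G., Uniruledness of stable base loci of adjoint linear systems with and without Mori theory. arXiv:0902.1142.

\bibitem{CDG} Campo L., DeVleming K. and Duarte Guerreiro T., K-stability of complete intersections. arXiv:2608.09293.

\bibitem{CP} Cheltsov I. and Park J., Total log canonical thresholds and generalized Eckardt points. Sb. Math. {\bf 193} (2002), 779--789.

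\bibitem{dFEM} de Fernex T., Ein L. and Musta\c t\u a M., Multiplicities and log canonical threshold. J. Algebraic Geom. {\bf 13} (2004), 603--615.

\bibitem{dFM} de Fernex T. and Musta\c t\u a M., The volume of a set of arcs on a variety. Rev. Roumaine Math. Pures Appl. {\bf 60} (2015); arXiv:1506.06424.

\bibitem{EP} Eckl Th. and Pukhlikov A.V., On the global log canonical threshold of Fano complete intersections. arXiv:1412.4952.

\bibitem{Fuj} Fujita K., K-stability of Fano manifolds with not small alpha invariants. J. Inst. Math. Jussieu {\bf 18} (2019), 519--530.

\bibitem{HM} Hacon C. and McKernan J., Boundedness of pluricanonical maps of varieties of general type. Invent. Math. {\bf 166} (2006), 1--25.

\bibitem{Kaw} Kawamata Y., Subadjunction of log canonical divisors, II. Amer. J. Math. {\bf 120} (1998), 893--899.

\bibitem{Kol} Koll\'ar J., Singularities of pairs. In: Algebraic Geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. {\bf 62}, Part 1, AMS, 1997, 221--287.

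\bibitem{Laz} Lazarsfeld R., Positivity in Algebraic Geometry II. Springer, 2004.

\bibitem{P05} Pukhlikov A.V., Birational geometry of Fano direct products. Izv. Math. {\bf 69} (2005), 1225--1255.

\bibitem{P06} Pukhlikov A.V., Birational geometry of algebraic varieties with a pencil of Fano complete intersections. Manuscripta Math. {\bf 121} (2006), 491--526.

\bibitem{Pbook} Pukhlikov A.V., Birationally Rigid Varieties. Math. Surveys and Monographs {\bf 190}, AMS, 2013.

\bibitem{P17} Pukhlikov A.V., Canonical and log canonical thresholds of Fano complete intersections. arXiv:1704.00021.

\bibitem{P23} Pukhlikov A.V., Birationally rigid Fano-Mori fibre spaces. arXiv:2305.16219.

\bibitem{Tak} Takayama S., Pluricanonical systems on algebraic varieties of general type. Invent. Math. {\bf 165} (2006), 551--587.

\bibitem{Yu} Yu C., Dimensions of Fano schemes of lines on hypersurfaces. arXiv:2610.38812.

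\bibitem{Zh} Zhuang Z., Birational superrigidity and K-stability of Fano complete intersections of index one (with an appendix written jointly with C. Stibitz). Duke Math. J. {\bf 169} (2020), 2205--2229; arXiv:1802.08389.

\end{thebibliography}

\end{document}
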